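# Special Divisors on Real Curves; The Dimension of the Real Brill–Noether Loci

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Brill–Noether existence theorem holds for every real algebraic curve, up to an error which, for linear series of fixed dimension, is logarithmic in the genus. Existence, and an estimate for the dimension of the real Brill–Noether locus, are obtained from the index bundle of the real Cauchy–Riemann operators.

## 1. Introduction

Kempf [Ke] and Kleiman and Laksov [KL] proved that a complex curve of genus $g$ carries a line bundle of degree $d$ with at least $r+1$ independent sections whenever
$$\rho=g-(r+1)(g-d+r)\ge 0 .$$
Moreover, if $g-d+r\ge0$, these bundles form a set of dimension at least $\rho$. Over the real numbers the theorem is false. For instance, a canonical curve of genus $4$ lying on an ellipsoid has two pencils of degree $3$, and they are complex conjugate. The real Brill–Noether problem asks how much of the theorem survives.

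In [Pe] Pejsachowicz estimated the dimension of the set of bifurcation points of a family of Fredholm maps. He showed that this set meets every cycle on which a suitable characteristic class of the index bundle is nonzero. He then evaluated the class on explicit cycles, where the question becomes one about the divisibility of an integer.

We apply this scheme to the Cauchy–Riemann operators of the real line bundles on a real curve, and solve the real Brill–Noether problem asymptotically for every $r$. Each real curve of genus $g$ has a real line bundle with $r+1$ independent sections and degree at most
$$\frac{r}{r+1}\,g+O_r(\log g),$$
and the leading term is optimal. If $\rho$ exceeds a multiple of $\log g$, the set of such bundles of degree $d$ has dimension at least $\rho-O_r(\log g)$. We do not determine the exact threshold, and we do not know whether the logarithm is needed.

The argument runs as follows. Moving points along loops on the curve, we map a product of two-dimensional tori to the real Picard variety, and we compute the index bundle on it. This bundle has order two in $KO$-theory. The Wu classes used in [Pe] vanish on it, and so, for $r\ge2$ and $g-d+r\ge3$, does the relevant polynomial in the Stiefel–Whitney classes. We use instead an Euler class in Morava $E$-theory of height $r+1$. In that theory a factor $2$ in a characteristic number does not destroy the obstruction. It only costs a number of dimensions bounded in terms of $r$. The characteristic number that occurs is a multinomial coefficient, and it contains $O_r(\log g)$ factors $2$.

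Real special divisors were studied by Gross and Harris [GH], Chaudhary [Ch], and Coppens and Martens [CM]. The last paper proves the complex bound for pencils on curves with real points when $g=2^j-2$. In those genera the number of complex solutions is odd. For $\rho=0$ that number is the degree of a Grassmannian, which is even as soon as $r\ge2$ and $g-d+r\ge3$ [Be]. For $r\geq 2$ we know of no earlier bound $d\le cg$ with $c<1$ that is valid for all real curves of large genus.

For pencils on curves with real points, Ballico [Ba] states a bound of the form $g/2+O(1)$, as an application of a result on the dimension of complex Brill–Noether loci. We have not verified that deduction and do not use it. If it is granted, what is new here for $r=1$ is the dimension estimate, the control of the component of the Picard group, and the case without real points.

The exchange of powers of $2$ for dimensions comes from the work of Astey [As] and Davis [Da] on immersions of projective spaces. They used complex cobordism and Brown–Peterson theory on a product of two real projective spaces. Section 3 is a version of their method for any number of factors. The link between $E$-theory and level structures, on which it rests, is due to Hopkins, Kuhn and Ravenel [HKR] and Strickland [St]. The determinant of the real index bundle was studied by Okonek and Teleman [OT].

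Section 2 contains the statement of the main result, Theorem 2.1. In Section 3 we give a condition on the index bundle of a real Fredholm family that forces a kernel of prescribed size. In Section 4 we compute the index bundle for real curves and prove Theorem 2.1. Section 5 discusses sharpness, projective embeddings, and genera for which the error is bounded.

## 2. The main theorem

Let $C$ be a smooth, projective, geometrically connected curve over $\mathbb R$ of genus $g\ge2$. Write $X=C(\mathbb C)$, and let $\sigma\colon X\to X$ be complex conjugation. The set $C(\mathbb R)$ consists of $s\ge0$ circles, called *ovals*.

Let $\operatorname{Pic}^d(C)$ be the set of isomorphism classes of line bundles of degree $d$ on $C$, defined over $\mathbb R$. It is open and closed in the real locus of the Picard variety. Its connected components are cosets of a $g$-dimensional torus, the identity component of $\operatorname{Pic}^0(C)$ [GH]. The *real Brill–Noether locus* is
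$$W^r_d(C)=\{L\in \operatorname{Pic}^d(C):\ \dim_{\mathbb R}H^0(C,L)\ge r+1\}.$$
It is a compact semialgebraic set, so its covering dimension is the largest dimension of a stratum.

A line bundle on $C$ restricts to a topological real line bundle on each oval. We call it *even* on the oval if this restriction is trivial, and *odd* otherwise. It is odd exactly when its divisors have odd degree on that oval. Parity is a homomorphism to $\mathbb Z_2$ and a torus is divisible, so parity is constant on each component $P$ of $\operatorname{Pic}^d(C)$. Let $\delta(P)$ be the number of ovals on which the elements of $P$ are odd.

If $d$ is even and $x\in X$ is not real, the component containing $\mathcal O(\frac d2(x+\sigma x))$ has $\delta=0$. If $d$ is odd and $s>0$, there is a component with $\delta=1$. If $d$ is odd and $s=0$, then $\operatorname{Pic}^d(C)$ is empty.

Put
$$\varepsilon(g,r)=2^{r+2}(r+1)^3\log_2 g .$$
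Given a component $P$ of $\operatorname{Pic}^d(C)$, we assume:

- $H_1)$ $\ r\ge1$ and $g-d+r\ge1$.
- $H_2)$ $\ \rho\ge\delta(P)+\varepsilon(g,r)$.

When $g-d+r\le 0$, the Riemann–Roch theorem gives $W^r_d(C)=\operatorname{Pic}^d(C)$, so the second part of $H_1$ excludes only a trivial case.

**Theorem 2.1.** *If $H_1$ and $H_2$ hold, then*

*i) $P$ contains a line bundle with at least $r+1$ independent sections;*

*ii) the dimension of $W^r_d(C)\cap P$ is at least $\rho-\varepsilon(g,r)$.*

Let $d_r(g)$ be the least integer such that every real curve of genus $g$ has a real line bundle of degree at most $d_r(g)$ with $r+1$ independent sections.

**Corollary 2.2.** *For $g\ge2$ and $r\ge1$,*
$$\frac{rg}{r+1}+r\ \le\ d_r(g)\ \le\ \frac{rg}{r+1}+r+2+2^{r+2}(r+1)^2\log_2g .$$

*Proof.* We have $\rho=(r+1)d-rg-r(r+1)$. For the upper bound, take the least even $d$ with $\rho\ge\varepsilon(g,r)$ and a component with $\delta=0$. Then apply Theorem 2.1, or Riemann–Roch if $g-d+r\le0$.

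Curves with real points are Zariski dense in the moduli space, so some of them are general as complex curves. On those, a $g^r_d$ exists only if $\rho\ge0$ [ACGH, Ch. V]. This gives the lower bound. ∎

## 3. Characteristic classes and kernels of Fredholm families

Consider a family of real Fredholm operators over a compact space, and a finite-dimensional subspace $V$ transverse to all their images. The preimages of $V$ form a vector bundle $U$, and the family restricts to a homomorphism $\Phi\colon U\to V$ with the same kernels. We may therefore work with homomorphisms $\Phi\colon U\to V$ of real vector bundles. The *index bundle* of $\Phi$ is $\operatorname{Ind}\Phi=[U]-[V]$, an element of the group $KO$ of the base.

Let $\Lambda$ be the complex line bundle of degree one on the torus $T^2$. Let $B_h=(T^2)^h$, and let $\Lambda_j$ be the pullback of $\Lambda$ from the $j$-th factor. As real bundles, $\Lambda\cong\bar\Lambda$ and $\Lambda\oplus\bar\Lambda$ is trivial. Hence $\Lambda_j-2$ is equal to its own negative in $KO(B_h)$.

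Fix $k\ge2$. Let $\alpha(m)$ be the number of ones in the binary expansion of $m$. By Legendre's formula, the exponent of $2$ in a multinomial coefficient
$$\binom h\beta=\frac{h!}{\beta_1!\cdots\beta_k!}$$
is $\sum_i\alpha(\beta_i)-\alpha(h)$. Put
$$\nu(m)=k\,\alpha(m)-\alpha(km),\qquad \ell(m)=2^{k-1}\nu(m)+k .$$
We call $m\ge1$ *admissible* if it is divisible by a power $2^t\ge(k-1)\,\ell(m)$. In particular $m\ge\ell(m)$.

**Theorem 3.1.** *Let $m$ be admissible and $h=km$. Let $\Phi$ be a homomorphism of real vector bundles over $B_h$ with*
$$\operatorname{Ind}\Phi=\iota+\sum_{j=1}^h(\Lambda_j-2),\qquad \iota\in\mathbb Z,\quad \iota\ge-2\,(m-\ell(m)).$$
*Then $\dim\ker\Phi_z\ge k$ for some $z\in B_h$.*

The proof uses two published results. Let $\kappa=\overline{\mathbb F}_2$.

**(E1)** (Goerss–Hopkins–Miller [GoH].) There is an $E_\infty$ ring spectrum $\mathbf E$, Morava $E$-theory of height $k$ at the prime $2$. It is $2$-periodic, its odd coefficient groups vanish, and $\mathbf E^0=W(\kappa)[[u_1,\dots,u_{k-1}]]$. Complex vector bundles have Thom classes, and multiplicative Euler classes $e$, in degree $0$. For line bundles,
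$$e(\zeta\otimes\zeta')=F(e(\zeta),e(\zeta')),$$
where $F$ is the universal deformation of a formal group law of height $k$ over $\kappa$. We write $[2](x)=F(x,x)$.

**(E2)** (Drinfeld [Dr, Proposition 4.3].) There is a complete regular local $\mathbf E^0$-algebra $(R,\mathfrak m)$ of dimension $k$, with residue field $\kappa$, and a homomorphism $\lambda\colon\mathbb F_2^k\to(\mathfrak m,F)$ with the following properties. The polynomial $\prod_v(T-\lambda(v))$ divides $[2](T)$ in $R[[T]]$. The images $\xi_1,\dots,\xi_k$ under $\lambda$ of the standard basis generate $\mathfrak m$.

Fix $n\ge1$ and let $I=(\xi_1^n,\dots,\xi_k^n)\subset R$. Let $Z=(\mathbb{RP}^{2n-1})^k$, with tautological real line bundles $H_1,\dots,H_k$. Put
$$A_0=\mathbf E^0[[x_1,\dots,x_k]],$$
and map $A_0$ to $\mathbf E^0(Z)$ by $x_i\mapsto e(H_i\otimes\mathbb C)$.

**Lemma 3.2.** *If $f\in A_0$ maps to zero in $\mathbf E^0(Z)$, then $f(\xi_1,\dots,\xi_k)\in I$.*

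*Proof.* The substitution $x_i\mapsto\xi_i$ is a surjection $A_0\to R$ between regular local rings of dimensions $2k$ and $k$. Its kernel is therefore generated by a regular sequence $f_1,\dots,f_k$. It contains each $[2](x_i)$, because $\lambda$ is a homomorphism. Put $f_{k+i}=x_i^n$. Then $f_1,\dots,f_{2k}$ is a regular sequence, and the ideal $J$ it generates satisfies $A_0/J=R/I$.

Let $Y=(\mathbb{CP}^\infty)^k$, with tautological line bundles $\zeta_i$. Let $A=\mathbf E^{Y}$ be the $E_\infty$ ring spectrum of $\mathbf E$-valued functions on $Y$. It has $\pi_0A=A_0$ and no odd homotopy groups. Write $A/f_j$ for the cofibre of multiplication by $f_j$, and put
$$Q=A/f_1\wedge_A\dots\wedge_A A/f_{2k}.$$
By regularity, $\pi_0Q=A_0/J$.

Every element of $J$ acts on $Q$ by a null-homotopic map of $A$-modules (compare [EKMM, Ch. V]). Indeed, $\pi_1(A/f_j)=0$ because $A_0$ is a domain. Hence restriction
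$$[A/f_j,A/f_j]_A\to[A,A/f_j]_A=A_0/(f_j)$$
is injective. So $f_j$ acts as zero on $A/f_j$, and consequently on $Q$.

Let the circle act on $S^{2n-1}\times S^1$ with weights $1$ and $2$. The action is free, the quotient is $\mathbb{RP}^{2n-1}$, and the associated line bundle is the complexified tautological bundle. It follows that $Z$ is homotopy equivalent, over $Y$, to the fibre product of the sphere bundles of the $2k$ bundles $\zeta_i^{\oplus n}$ and $\zeta_i^{\otimes2}$. Their Euler classes $x_i^n$ and $[2](x_i)$ lie in $J$.

Forming these sphere bundles one at a time gives a tower $Z\simeq Z_{2k}\to\dots\to Z_0=Y$. By the Thom isomorphism, the $A$-module $\mathbf E^{Z_j}$ is the cofibre of multiplication by an element $e_j\in J$ on $\mathbf E^{Z_{j-1}}$. Any $A$-module map $\theta\colon\mathbf E^{Z_{j-1}}\to Q$ satisfies $\theta\circ e_j\simeq e_j\circ\theta\simeq0$, so it extends over $\mathbf E^{Z_j}$.

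Thus the canonical map $A\to Q$ factors through $\mathbf E^Z$. On $\pi_0$, this says that $A_0\to R/I$ factors through $\mathbf E^0(Z)$. ∎

Since $R$ is regular, its graded ring for the $\mathfrak m$-adic filtration is the polynomial ring $\kappa[\bar\xi_1,\dots,\bar\xi_k]$. The *initial form* of a nonzero element of $R$ is its class in the lowest degree, and that degree is its *order*.

**Lemma 3.3.** *i) The element $2\in R$ has order $2^k-1$. Its initial form is a nonzero constant times*
$$c=\prod_{0\ne v\in\mathbb F_2^k}(v_1\bar\xi_1+\dots+v_k\bar\xi_k).$$

*ii) An element of $R$ does not lie in $I$ if its initial form contains a monomial with all exponents smaller than $n$.*

*Proof.* i) Modulo $\mathfrak m$, the series $[2](T)$ is a unit times $T^{2^k}$, since the height is $k$. Hence its quotient by $\prod_v(T-\lambda(v))$ is a unit. Comparing coefficients of $T$ shows that $2$ is a unit times $\prod_{v\neq0}\lambda(v)$. Finally, $\lambda(v)\equiv\sum v_i\xi_i$ modulo $\mathfrak m^2$.

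ii) The graded ring of $R/I$ is a quotient of $\kappa[\bar\xi]/(\bar\xi_1^n,\dots,\bar\xi_k^n)$. Both have length $n^k$, so they coincide. An element as in the statement therefore has nonzero image in $R/I$. ∎

**Lemma 3.4.** *Let $m$ be admissible. Suppose that $\beta_1+\dots+\beta_k=km$, that $\beta_i>m-\ell(m)$ for all $i$, and that $\beta\ne(m,\dots,m)$. Then the exponent of $2$ in $\binom{km}{\beta}$ is larger than $\nu(m)$.*

*Proof.* Write $m=2^tq$ with $2^t\ge(k-1)\ell(m)$, and $\beta_i=m+\eta_i$. The $\eta_i$ have sum zero and are larger than $-\ell(m)$. Hence $|\eta_i|<2^t$.

If $\eta_i>0$, then $\alpha(\beta_i)=\alpha(m)+\alpha(\eta_i)>\alpha(m)$. If $\eta_i<0$, then
$$\alpha(\beta_i)=\alpha(q-1)+\alpha(2^t+\eta_i)\ge\alpha(q-1)+1\ge\alpha(m).$$
At least one $\eta_i$ is positive, so $\sum\alpha(\beta_i)>k\alpha(m)$. ∎

*Proof of Theorem 3.1.* Write $\nu=\nu(m)$, $\ell=\ell(m)$ and $b=m-\ell$. Enlarging the target of $\Phi$ by a trivial bundle does not change the kernels, so we may assume $\iota=-2b$. Adding to $\Phi$ the identity of a suitable bundle, we may also assume that its source is the trivial bundle $\mathbb R^{2n}$, with $n$ as large as we like.

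The target $V$ then has class $2n+2b+\sum(\Lambda_j-2)$. For $n$ large, this gives an isomorphism of real bundles
$$V\cong\Lambda_1\oplus\dots\oplus\Lambda_h\oplus\mathbb C^{\,n+b-h}.$$
We use it to regard $V$ as a complex bundle. The map $\Phi$ is only real linear.

Suppose that $\dim\ker\Phi_z<k$ for all $z$. On $B_h\times Z$ consider the complex vector bundle
$$\mathcal V=\bigoplus_{i=1}^k V\otimes_{\mathbb R}H_i\ \oplus\ \bigoplus_{i<j}H_i\otimes H_j\otimes\mathbb C .$$
Represent a point of $Z$ by unit vectors $v_1,\dots,v_k\in\mathbb R^{2n}$. The vectors $\Phi_zv_i$ and the numbers $\langle v_i,v_j\rangle$ define a section of $\mathcal V$. A zero of this section would be an orthonormal $k$-frame in $\ker\Phi_z$. So the section has no zeros, and $e(\mathcal V)=0$.

Put $y_j=e(\Lambda_j)$ and $\Delta=\prod_{i<j}F(x_i,x_j)$. Since $V\otimes_{\mathbb R}H_i=V\otimes_{\mathbb C}(H_i\otimes\mathbb C)$, we have
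$$e(\mathcal V)=\Delta\,\prod_{i=1}^k\Big(x_i^{\,n+b-h}\prod_{j=1}^hF(x_i,y_j)\Big).$$

The bundle $\Lambda$ is induced by a map $T^2\to S^2$ of degree one, which has a stable section. Hence $y_j^2=0$, and the square-free monomials in the $y_j$ are linearly independent over $\mathbf E^0(Z)$. In particular, the coefficient of $y_1\cdots y_h$ in $e(\mathcal V)$ vanishes in $\mathbf E^0(Z)$.

Write $F(x,y)\equiv x+\phi(x)y$ modulo $y^2$, where $\phi$ is a power series with $\phi(0)=1$. The coefficient in question is the image of
$$f=\Delta\,(x_1\cdots x_k)^{n+b-h}\Big(\sum_i\phi(x_i)\prod_{l\ne i}x_l\Big)^{h}
=\Delta\sum_{|\beta|=h}\binom h\beta\prod_{i=1}^k\phi(x_i)^{\beta_i}\,x_i^{\,n+b-\beta_i}. \tag{3.1}$$
By Lemma 3.2, $f(\xi)\in I$. We show that this is impossible.

Substitute $x_i=\xi_i$ in the last sum of (3.1). The terms with some $\beta_i\le b$ lie in $I$. Let $f'$ be the sum of the other terms, so that $f'\in I$ as well. By Lemma 3.3 i), the term indexed by $\beta$ has order
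$$\binom k2+k(n+b)-h+(2^k-1)\cdot\Big(\text{exponent of $2$ in }\binom h\beta\Big).$$
By Lemma 3.4, the term $\beta=(m,\dots,m)$ is the only term of least order in $f'$. The initial form of $f'$ is therefore a nonzero constant times
$$c^{\,\nu}\ \prod_{i<j}(\bar\xi_i+\bar\xi_j)\ \prod_i\bar\xi_i^{\,n-\ell}.$$

Order the monomials lexicographically, with $\bar\xi_1>\dots>\bar\xi_k$. In the leading monomial of this product, $\bar\xi_i$ has exponent
$$2^{k-i}\nu+(k-i)+n-\ell\ \le\ 2^{k-1}\nu+k-1+n-\ell\ =\ n-1 .$$
By Lemma 3.3 ii), $f'\notin I$. This contradiction proves the theorem. ∎

## 4. Proof of the main theorem

For a line bundle $L$ on $C$, the space $H^0(C,L)$ is the kernel of the Cauchy–Riemann operator of $L$ acting on the $\sigma$-invariant sections over $X$. We construct a family of line bundles to which Theorem 3.1 applies. The connecting homomorphism of sheaf cohomology will serve as the finite-dimensional model of the family of operators.

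**Lemma 4.1.** *For $p\ge0$, the real bundle $\mathbb R\oplus\Lambda_1\oplus\dots\oplus\Lambda_p$ over $B_p$ is induced, by a smooth map $B_p\to(S^1)^{2p+1}$, from the sum of the Möbius bundles of the factors.*

*Proof.* Every real line bundle on a torus is induced from the Möbius bundle by a smooth map to the circle. So it suffices to split the given bundle into real line bundles.

Let $\mu',\mu''$ be the Möbius bundles of the two factors of $T^2$. The bundles $\mathbb R\oplus\Lambda$ and $\mu'\oplus\mu''\oplus(\mu'\otimes\mu'')$ are orientable, have rank three, and have $w_2\neq0$. They are therefore isomorphic.

Suppose that $\mathbb R\oplus\Lambda_1\oplus\dots\oplus\Lambda_{p-1}$ has been split, and let $\mu$ be one of the summands. The bundle $\mu\otimes\mathbb C$ is trivial, because the integral cohomology of a torus has no torsion. Hence $\mu\otimes_{\mathbb R}\Lambda_p\cong\Lambda_p$, and
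$$\mu\oplus\Lambda_p\cong\mu\otimes(\mathbb R\oplus\Lambda_p)$$
is a sum of three line bundles. The lemma follows by induction. ∎

**Lemma 4.2.** *Let $P$ be a component of $\operatorname{Pic}^d(C)$, and let $0\le 2h\le g-3-\delta(P)$. There is a smooth map $z\mapsto N_z$ from $B_h$ to the identity component of $\operatorname{Pic}^0(C)$ with the following property. For each $M\in P$ there is a homomorphism $\Phi$ of real vector bundles over $B_h$ such that*
$$\ker\Phi_z\cong H^0(C,M\otimes N_z),\qquad \operatorname{Ind}\Phi=d+1-g+\sum_{j=1}^h(\Lambda_j-2).$$

*Proof.* The quotient $X/\sigma$ is a compact surface with $s$ boundary circles and Euler characteristic $1-g$. It is thus a sphere with $h_0$ handles, $c_0\le2$ cross-caps and $s$ holes, where
$$2h_0+c_0+s=g+1.$$
Over the interior of this surface, $X\to X/\sigma$ is the orientation cover. The handles therefore lift to one-holed tori $X_1,\dots,X_{h_0}\subset X$ such that all the $X_j$ and $\sigma X_j$ are pairwise disjoint. In $X_j$ choose smooth simple loops $\gamma_j,\gamma_j'$ that cross transversally at exactly one point.

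Write $\delta=\delta(P)$. The elements of $P$ are even on $s-\delta$ ovals. If $s>\delta$, choose among them ovals $O_1,\dots,O_{2p+1}$ with $p$ as large as possible. If $s=\delta$, choose none and put $p=0$. In both cases $2p\ge s-\delta-2$, so
$$2(h_0+p)\ge g-3-\delta\ge2h. \tag{4.1}$$

Let $B'$ be the product of the tori $\gamma_j\times\gamma_j'$ and of the chosen ovals. A point $z=((p_j,q_j)_j,(o_i)_i)$ of $B'$ determines the real divisor
$$D_z=\sum_j(p_j+q_j+\sigma p_j+\sigma q_j)+\sum_io_i .$$
Fix $z_0\in B'$ and put $N_z=\mathcal O(D_z-D_{z_0})$. This is a smooth map from $B'$ to the identity component of $\operatorname{Pic}^0(C)$.

Let $M\in P$. Choose a non-real point $x$ outside all the $X_j$ and $\sigma X_j$. Let $G$ be a positive multiple of $x+\sigma x$ so large that $N=M(-D_{z_0}-G)$ has negative degree. The bundle $N$ is odd on each $O_i$, and $N(G+D_z)=M\otimes N_z$. Since $H^0(C,N)=0$, there is an exact sequence of real vector spaces
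$$0\to H^0(C,M\otimes N_z)\to U_z\xrightarrow{\ \Phi_z\ }H^1(C,N),\qquad U_z=H^0\big(N(G+D_z)|_{G+D_z}\big).$$
The spaces $U_z$ form a vector bundle $U$, and $\Phi$ is continuous. Indeed, both are pulled back from the corresponding algebraic objects on a symmetric product of $C$, which are defined over $\mathbb R$. The target of $\Phi$ is trivial. By Riemann–Roch, $\operatorname{Ind}\Phi$ has rank $d+1-g$.

The divisor $G+D_z$ is a sum of pieces with disjoint supports: one at $\{x,\sigma x\}$, one on each $O_i$, and one in each $X_j\cup\sigma X_j$. Near a given piece, the line bundles of the other pieces are trivialized by their canonical sections. So $U$ splits into the following summands.

*The piece $G$* contributes a constant vector space.

*The point $o_i$* contributes the line $(N\otimes TC)|_{o_i}$. The tangent bundle of $O_i$ is trivial and $N$ is odd on $O_i$. This summand is therefore the Möbius bundle of the factor $O_i$.

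*The $j$-th handle* contributes the $\sigma$-invariant sections over $p_j+q_j+\sigma p_j+\sigma q_j$. Restriction to $X_j$ identifies these with the complex vector space in the middle of the exact sequence
$$0\to N(p_j)|_{p_j}\to H^0\big(N(p_j+q_j)|_{p_j+q_j}\big)\to N(p_j+q_j)|_{q_j}\to0 .$$
The complex line bundle on the left is pulled back from the circle $\gamma_j$, so it is trivial. The one on the right is the tensor product of a bundle pulled back from $\gamma_j'$ with the restriction to $\gamma_j\times\gamma_j'$ of the line bundle of the diagonal of $X\times X$. The canonical section of the latter has exactly one zero on $\gamma_j\times\gamma_j'$, and it is transversal. The right-hand bundle thus has degree $\pm1$. As a real bundle, this summand is $\Lambda\oplus\mathbb R^2$.

Use the identity on the tori $\gamma_j\times\gamma_j'$ and the map of Lemma 4.1 on the ovals. This gives a smooth map $B_{h_0+p}\to B'$, independent of $M$, which pulls $U$ back to the sum of $\Lambda_1,\dots,\Lambda_{h_0+p}$ and a trivial bundle. By (4.1) we can restrict it to $B_h$ by fixing the remaining factors. ∎

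The next proposition is the precise form of our result. Admissibility and $\ell(m)$ refer to $k=r+1$.

**Proposition 4.3.** *Let $r\ge1$, $k=r+1$, and let $P$ be a component of $\operatorname{Pic}^d(C)$. Suppose that $m$ is admissible and*
$$2km\le g-3-\delta(P),\qquad g-1-d\le2\,(m-\ell(m)).$$
*Then $W^r_d(C)\cap P$ is nonempty and has dimension at least $g-2km$.*

*Proof.* Put $h=km$ and $W=W^r_d(C)\cap P$. By Lemma 4.2 and Theorem 3.1, for every $M\in P$ there is a point $z\in B_h$ with $M\otimes N_z\in W$. In other words, $W$ meets every translate in $P$ of the cycle $z\mapsto N_z$. Hence the map
$$B_h\times W\to P,\qquad (z,L)\mapsto L\otimes N_z^{-1},$$
is surjective. The set $W$ is a finite union of smooth strata, and the map is smooth on the product of $B_h$ with each of them. By Sard's theorem, $2h+\dim W\ge\dim P=g$. ∎

*Proof of Theorem 2.1.* Put $k=r+1$ and $a=g-d+r$, so that $g=ka+\rho$. Put
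$$\ell_0=2^{k-1}k\log_2g,\qquad\text{so that}\qquad \varepsilon(g,r)=4k^2\ell_0 .$$
Let $2^t$ be the least power of two that is at least $(k-1)\ell_0$. Let $m$ be the least multiple of $2^t$ that is at least $a/2+\ell_0$.

Since $2^t<2(k-1)\ell_0$, we have $m<a/2+(2k-1)\ell_0$. As $2k\ell_0>3$, this gives
$$2km+3<ka+\varepsilon(g,r). \tag{4.2}$$
By $H_2$, the right-hand side is at most $g-\delta(P)$. This is the first condition of Proposition 4.3.

In particular $m\le g/4$, so $\alpha(m)\le\log_2g-1$ and
$$\ell(m)\le2^{k-1}k(\log_2g-1)+k\le\ell_0 .$$
Hence $m$ is admissible. Moreover,
$$g-1-d=a-k\le2(m-\ell_0)\le2(m-\ell(m)),$$
which is the second condition.

Thus $W^r_d(C)\cap P$ is nonempty and has dimension at least $g-2km$. By (4.2), this is larger than $\rho-\varepsilon(g,r)$. ∎

**Remark 4.4.** Stiefel–Whitney classes cannot replace the Euler class of Section 3. By Lemma 4.1, our index bundle is stably a sum of real line bundles, and their classes $w_1$ have square zero. A Schur polynomial in square-zero variables is an elementary symmetric function multiplied by a number of standard tableaux. So the mod $2$ Porteous class of the locus $\dim\ker\ge k$ is $w_{ka}$ multiplied by the degree of the Grassmannian of $k$-planes in $\mathbb C^{k+a}$. That degree is even whenever $k,a\ge3$ [Be].

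## 5. Other results

We first show that the term $\delta(P)$ in $H_2$ cannot be lowered. Consequently, for components with $\delta\le g-2$ odd ovals, the least value of $\rho$ that guarantees existence on every curve lies between $\delta$ and $\delta+\varepsilon(g,r)$.

**Theorem 5.1.** *Assume $H_1$. Let $0\le\delta\le g-2$ and $\delta\equiv d \pmod 2$, and suppose that $\rho<\delta$. Then there are a real curve $C$ of genus $g$ and a component $P$ of $\operatorname{Pic}^d(C)$ with $\delta(P)=\delta$ and $W^r_d(C)\cap P=\emptyset$.*

*Proof.* Take a real curve $C'$ of genus $g-\delta$ that has a real point and is general as a complex curve. Identify $\delta$ non-real points with their conjugates. The result is an irreducible real curve $C_0$ with $\delta$ solitary nodes. Choose a real smoothing $C_\tau$ which has the form $x^2+y^2=\tau$ near each node. For small $\tau>0$, each node is replaced by a small oval.

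Let $P_\tau$ be a component of $\operatorname{Pic}^d(C_\tau)$ that is odd exactly on the small ovals. It exists because $\delta\equiv d \pmod 2$. Suppose that $P_\tau$ contains a bundle $L_\tau$ with $r+1$ independent sections, for a sequence $\tau\to0$.

The relative compactified Jacobian of the family is proper. It carries a universal sheaf defined over $\mathbb R$, because the family has a real section through smooth points [AK]. So a subsequence of the $L_\tau$ converges to a real torsion-free sheaf $\mathcal F$ on $C_0$, of rank one and degree $d$. By semicontinuity, $\mathcal F$ has at least $r+1$ independent sections.

If $\mathcal F$ were locally free at a node, the universal sheaf would have a real local generator there. Then $L_\tau$ would be even on the corresponding small oval, which it is not. So $\mathcal F$ fails to be locally free at every node, and it is the direct image of a line bundle of degree $d-\delta$ on $C'$.

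The Brill–Noether number of $(g-\delta,r,d-\delta)$ is $\rho-\delta<0$. This contradicts the generality of $C'$. ∎

For curves that are general in moduli, existence implies a stronger conclusion.

**Theorem 5.2.** *Assume $H_1$ and $H_2$, and suppose that $C$ is general as a complex curve. Then $W^r_d(C)\cap P$ has dimension exactly $\rho$. If $r\ge3$, it contains a bundle that embeds $C$ in $\mathbb P^r_{\mathbb R}$. If $r=2$, it contains a bundle that maps $C$ birationally onto a real plane curve of degree $d$.*

*Proof.* Let $G^r_d$ be the variety of linear series, which is defined over $\mathbb R$. By the theorems of Gieseker and of Fulton and Lazarsfeld, it is smooth of dimension $\rho$ and, since $\rho>0$, geometrically irreducible [ACGH, Ch. V]. By Theorem 2.1 it has real points lying over $P$. They form an open subset of its real locus, and hence a Zariski dense manifold of dimension $\rho$.

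The complete series form a dense Zariski open subset of $G^r_d$, which maps injectively to the Picard variety. This gives the dimension. The general series is an embedding if $r\ge3$, and it is base-point free and birational if $r=2$ [EH]. Zariski density provides real series over $P$ with these properties. ∎

Thus a general real curve has a real plane model of degree $\frac23g+O(\log g)$, and a real embedding in $\mathbb P^3$ of degree $\frac34g+O(\log g)$.

Along suitable sequences of genera, the logarithm can be dropped.

**Theorem 5.3.** *Let $k=r+1\ge2$ and $\ell_k=2^{k-1}(k-\alpha(k))+k$. If $2^t\ge(k-1)\ell_k$ and $g=2^{t+1}k+3$, then*
$$d_r(g)\le\frac{rg}{r+1}+2\ell_k+2 .$$

*Proof.* The number $m=2^t$ has $\ell(m)=\ell_k$ and is admissible. Apply Proposition 4.3 to the even degree $d=2^{t+1}r+2\ell_k+2$ and a component with $\delta=0$. Both inequalities of the proposition hold with equality, and $2^{t+1}r\le rg/(r+1)$. ∎

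For example, $\ell_3=7$. So every real curve of genus $g=3\cdot2^{t+1}+3$, with $t\ge4$, carries a real $g^2_d$ with $d=\frac23g+14$.

Finally, the involution $L\mapsto K_C\otimes L^{-1}$ exchanges $r+1$ and $g-d+r$, and preserves $\rho$ and $\delta$. When both numbers are at least $2$, Theorem 2.1 therefore holds with $\varepsilon$ computed from the smaller of them. Our method gives no information when both exceed $\log_2g$.
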